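\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Par}{\mathfrak{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rmk}{Remark}

\title[The Greene--Krantz conjecture]{The Greene--Krantz conjecture for domains with a plurisubharmonic defining function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth bounded domain in $\C^n$ with a plurisubharmonic defining function and a noncompact automorphism group is of finite type at every boundary point. This settles the Greene--Krantz conjecture, in every dimension, for the domains on which the Diederich--Forn\ae ss exponent one is attained, and in particular for all smooth bounded convex domains.

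It follows that, in this class, a nontrivial Levi core forces the automorphism group to be compact. It also follows, via a theorem of Bedford and Pinchuk, that every smooth bounded convex domain with noncompact automorphism group is biholomorphic to a polynomial ellipsoid.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a smooth bounded pseudoconvex domain $\Omega\subset\C^n$, $n\geq2$, with boundary $M$. This paper concerns the way in which degeneracy of the Levi form of $M$ restricts a global invariant of $\Omega$, its group $\Aut(\Omega)$ of holomorphic automorphisms.

A point $p\in M$ is an \textbf{orbit accumulation point} if $p=\lim\psi_j(o)$ for some $o\in\Omega$ and $\psi_j\in\Aut(\Omega)$. Such points exist exactly when $\Aut(\Omega)$ is noncompact. The \textbf{Greene--Krantz conjecture} \cite{GK} asserts that they are always of finite type in the sense of D'Angelo; see \cite{IK} for a survey.

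\medskip

Our starting point is the work of Dall'Ara and Mongodi \cite{DM}, which relates three invariants of a degenerate boundary. The \textbf{Levi core} is a distribution of null vectors of the Levi form. It is trivial on domains of finite type, and nontrivial when $M$ contains a complex curve. The \textbf{Diederich--Forn\ae ss index} is the supremum of the exponents $\eta\in(0,1]$ such that $-(-r)^\eta$ is plurisubharmonic on $\Omega$, near $M$, for some defining function $r$. The \textbf{D'Angelo class} is a family of one-forms on $M$ which, by \cite{DM}, determines the index through its behaviour on the core.

We study the domains for which the exponent $\eta=1$ is attained. In this case some D'Angelo form vanishes on all the null vectors of the Levi form. The core, on the other hand, may be very large, since the class contains every smooth bounded convex domain. We prove the conjecture for this class, in a stronger, global form.

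\begin{thm}\label{main_thm}
Let $\Omega\subset\C^n$ be a smooth bounded domain with a defining function that is plurisubharmonic on $\Omega$ near $M$. If $\Aut(\Omega)$ is noncompact, then every point of $M$ is of finite type.
\end{thm}

Two comments on the statement are in order.
\begin{enumerate}
\item Nothing is assumed about the way orbits approach $M$, the size of their limit set, or the presence of analytic discs in $M$.
\item The conjecture is stated for all smooth bounded pseudoconvex domains, and we do not prove it in that generality. The remark at the end of the paper records where the hypothesis is needed.
\end{enumerate}

\medskip

Let us review the earlier work. Wong \cite{Wong} and Rosay \cite{Rosay} showed that only the ball has a strongly pseudoconvex orbit accumulation point. Bedford and Pinchuk \cite{BP91,BP94} classified the domains with noncompact automorphism group that are convex or have Levi corank at most one, assuming that the whole boundary is of finite type. Without that assumption, partial results were obtained for special convex domains in $\C^2$ by Kim and Krantz \cite{KK}, for nontangential orbits in convex domains by Lee, Thomas and Wong \cite{LTW}, and in $\C^2$, under additional hypotheses, by Liu \cite{Liu}. The closest result we know is due to Zimmer \cite{Zimmer}: a smooth bounded convex domain is biholomorphic to a polynomial ellipsoid if its orbit accumulation points meet two different closed complex faces of the boundary. This leaves aside groups of parabolic nature, all of whose orbits tend to a single face.

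Theorem \ref{main_thm} has the following consequences.
\begin{enumerate}
\item[a)] If $\Omega$ is as in the theorem and its Levi core is nontrivial, then $\Aut(\Omega)$ is compact. Indeed, domains of finite type have trivial core \cite[Section 3]{DM}.
\item[b)] Every smooth bounded convex domain with noncompact automorphism group is biholomorphic to a polynomial ellipsoid $\{|z_1|^2+q(z_2,\dots,z_n)<1\}$, with $q$ a real weighted homogeneous polynomial. The Minkowski functional provides the defining function, and for convex domains of finite type the conclusion is the theorem of \cite{BP94}.
\item[c)] If $\Omega$ is as in the theorem, $\Aut(\Omega)$ is noncompact and the Levi form has corank at most one (as it always does for $n=2$), then $\Omega$ is biholomorphic to $\{|z_1|^{2m}+|z_2|^2+\dots+|z_n|^2<1\}$ for an integer $m\geq1$. For domains of finite type this is the theorem of \cite{BP91}.
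\end{enumerate}

\medskip

The proof begins with an idea of Frankel \cite{Frankel} and Bedford--Pinchuk \cite{BP91}: translations in the complex normal direction, pulled back along an orbit, converge to the flow of a holomorphic vector field $X$. The study of such a field at a boundary zero also goes back to Bedford and Pinchuk, who used finite type to reduce it to a polynomial model. We have no model, and we take no limit of rescaled domains. Instead, we show that $X$ vanishes to second order at an accumulation point, and we use its flow to move analytic discs towards and away from $M$. Their size is then governed by a single matrix $\cA$. If the eigenvalues of $\cA$ have positive real parts, the point is of finite type. If not, the point lies on a disc in $M$, and a global maximum principle gives a contradiction.

The sections are arranged as follows.
\begin{itemize}
\item Section \ref{basic_sec} contains the notation, some elementary estimates and the results we quote.
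\item Section \ref{field_sec} attaches a vector field to each orbit accumulation point.
\item Section \ref{parabolic_sec} studies the two-jet of this field.
\item Section \ref{transport_sec} develops the transport of discs.
\item Section \ref{proof_sec} proves Theorem \ref{main_thm}.
\end{itemize}

\section{Notation and basic estimates}\label{basic_sec}

From now on $\Omega$ has a defining function $r$ as in Theorem \ref{main_thm}. A \textbf{disc} is a holomorphic map defined on $\D_R=\{|\zeta|<R\}\subset\C$, and $\D=\D_1$. Vector fields of type $(1,0)$ are identified with $\C^n$-valued maps, and $J\varphi$ is the complex Jacobian determinant of $\varphi$.

\subsection{The defining function}

After composing $r$ with a convex nondecreasing function, we may assume that it is plurisubharmonic on all of $\Omega$. Put $\varrho=-r$. Then $\varrho$ is comparable on $\Omega$ to the distance from $M$, and the Hermitian form
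\[
L_y(\xi,\xi')=-\sum_{j,k}\varrho_{j\bar k}(y)\,\xi_j\overline{\xi'_k}
\]
is nonnegative on $\C^n$ for every $y\in\overline\Omega$. For $p\in M$ let $v_p$ be the linear form $2\partial\varrho_p$, let $H_p=\ker v_p$, and let $\nu_p$ be the inner normal vector with $v_p(\nu_p)=1$. We have
\begin{equation}\label{taylor}
\varrho(y+\xi)=\varrho(y)+2\Re\partial\varrho_y(\xi)+O(|\xi|^2).
\end{equation}
Cauchy's inequality on linear discs then gives, uniformly for holomorphic $F:\Omega\to\Omega$,
\begin{equation}\label{cauchy}
|dF_y(\xi)|\lesssim |\xi|\,\varrho(y)^{-1/2}+|\partial\varrho_y(\xi)|\,\varrho(y)^{-1}.
\end{equation}
By the minimum principle for $\varrho$, a locally uniform limit of holomorphic maps from a connected manifold to $\Omega$ has its image either in $\Omega$ or in $M$. We refer to this as \emph{tautness}.

Let $\Gamma$ be a disc in $M$. Then $v_\Gamma(\Gamma')=0$ and $L(\Gamma',\Gamma')=0$. Hence $L(\cdot,\Gamma')=0$, which says that \emph{$v_{\Gamma(\zeta)}$ is holomorphic in $\zeta$}. If $f$ is holomorphic on $\Omega$ and continuous on $\overline\Omega$, then $f\circ\Gamma$ is holomorphic too, because $\Gamma$ can locally be translated into $\Omega$.

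\subsection{Superharmonic functions}

Fix a ball $B\Subset\Omega$ and set $m(f)=\int_Bf$. If $f$ is positive and superharmonic on $\Omega$, the weak Harnack inequality and the Hopf lemma give
\begin{equation}\label{harnack}
\int_Ef\leq C_E\,m(f)\quad(E\Subset\Omega),\qquad f\gtrsim m(f)\,\varrho\quad\text{on }\Omega .
\end{equation}
A sequence of positive plurisuperharmonic functions $f_j$ with $m(f_j)=1$ has a subsequence converging in $W^{1,1}_{\rm loc}$ to a function $f$ of the same kind, and $f\leq\liminf f_j$ everywhere \cite[Section 4.1]{Hormander}. The value $+\infty$ is allowed.

If $f\geq0$ is superharmonic on $\D_R$ and $f\geq T$ on $\overline{\D}_{R_0}$, the minimum principle gives
\begin{equation}\label{two_circles}
f(\zeta)\geq T\,\frac{\log(R/|\zeta|)}{\log(R/R_0)}\qquad(R_0\leq|\zeta|<R).
\end{equation}

\begin{lem}\label{mass_lem}
There are $c_1,\delta_1>0$ with the following property. Let $q\in M$, $y=q+d\nu_q$ and $0<2d\leq\delta\leq\delta_1$. If $f\geq0$ is plurisuperharmonic on $\Omega$ and $f\geq1$ on $\Omega\cap B(y,cd)$, then
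\[
f\gtrsim d/\delta\qquad\text{on }B(q+\delta\nu_q,c_1\delta),
\]
with a constant depending only on $\Omega$ and $c>0$.
\end{lem}

\begin{proof}
The domain contains a ball of fixed radius tangent to $M$ at $q$. Let $x\in B(q+\delta\nu_q,c_1\delta)$. For small $c_1,\delta_1$, the complex line through $x$ and $y$ meets this ball in a round disc of radius $\approx1$. The distances of $y$ and $x$ from the boundary of the disc are $\approx d$ and $\approx\delta$, and $|x-y|\approx\delta$. The Green function of the disc with pole $y$ is therefore $\approx d/\delta$ at $x$. It is bounded on the circle of radius $c'd$ about $y$, for a small fixed $c'<c$. Compare it with $f$ outside that circle.
\end{proof}

\subsection{Quoted results}

Let $P$ and $K$ be the Bergman projection and the Bergman kernel of $\Omega$.
\begin{itemize}
\item[(Q1)] By H.~Cartan's theorem, $\Aut(\Omega)$ is a Lie group acting properly on $\Omega$. As in any Lie group, a one-parameter subgroup is either relatively compact or leaves every compact set as the parameter tends to $\pm\infty$.
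\item[(Q2)] The projection $P$ is bounded on each Sobolev space $W^s(\Omega)$, $s\geq0$ \cite{BS}. Hence automorphisms extend to diffeomorphisms of $\overline\Omega$ \cite{BL}. For every holomorphic polynomial $f$ and every $l$, there is $\Phi\in C^\infty(\overline\Omega)$ vanishing to order $l$ on $M$ with $P\Phi=f$ \cite{Bell81}. For $\varphi\in\Aut(\Omega)$ one then has
\begin{equation}\label{bell}
J\varphi\cdot(f\circ\varphi)=P\big(J\varphi\cdot(\Phi\circ\varphi)\big).
\end{equation}
\item[(Q3)] The points of finite type form an open subset of $M$ \cite{DAngelo}. Recall that the type of $p$ is the supremum of $\operatorname{ord}(\varrho\circ\gamma)/\operatorname{ord}(\gamma-p)$ over nonconstant holomorphic germs $\gamma:(\C,0)\to(\C^n,p)$.
\item[(Q4)] On a smooth bounded pseudoconvex domain where $P$ preserves $C^\infty(\overline\Omega)$, the kernel $K$ is smooth up to the boundary near $(q,p)\in M\times M$ whenever $p$ is of finite type and $q\neq p$ \cite{Bell86,Boas}.
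\end{itemize}

\section{The vector field of an orbit}\label{field_sec}

\subsection{Admissible pairs}

\begin{dfn}
Let $X$ be a holomorphic vector field on $\Omega$, and let $h>0$ be plurisuperharmonic with $m(h)=1$. The pair $(X,h)$ is \textbf{admissible} if:
\begin{enumerate}
\item $Xh=1/2$ in the sense of distributions;
\item for every $y\in\Omega$, the complex integral curve $s\mapsto\Theta_s(y)\in\Omega$ of $X$ through $y$ is defined for $\Re s>-h(y)$.
\end{enumerate}
\end{dfn}

The maps $\Theta_s$, $\Re s\geq0$, form a semigroup of holomorphic self-maps of $\Omega$. The maps $\theta_t=\Theta_{it}$, $t\in\R$, form a one-parameter subgroup of $\Aut(\Omega)$. For $\Re s\geq0$, condition (1) gives
\begin{equation}\label{shift}
h\circ\Theta_s=h+\Re s
\end{equation}
almost everywhere, and hence everywhere, since both sides are plurisuperharmonic. Let $z$ denote the identity map of $\C^n$. By (2) and Cauchy's inequalities in $s$,
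\begin{equation}\label{iterates}
|X^kz|\leq C\,k!\,h^{-k}\qquad(k\geq1).
\end{equation}

\begin{prp}\label{pair_prp}
If $(X,h)$ is admissible, then $X$ is smooth on $\overline\Omega$, and $X\varrho$ is real and nonnegative on $M$. Every sequence of admissible pairs has a subsequence along which the fields converge in $C^\infty(\overline\Omega)$ to the field of an admissible pair.
\end{prp}

\begin{proof}
By \eqref{iterates} and \eqref{harnack} we have $|X|\lesssim\varrho^{-1}$, and so $|\partial^\alpha X|\lesssim\varrho^{-1-|\alpha|}$, uniformly over admissible pairs. Let $f$ and $\Phi$ be as in (Q2), and put
\[
\Psi=X\Phi-\overline X\Phi+\Phi\operatorname{div}X.
\]
Given $s$, the $W^s$ norm of $\Psi$ is uniformly bounded if $l$ is large. The $t$-derivative of $J\theta_t\cdot(\Phi\circ\theta_t)$ is $iJ\theta_t\cdot(\Psi\circ\theta_t)$, which is continuous in $t$ with values in $L^2$. Differentiating \eqref{bell} at $t=0$ gives $Xf+f\operatorname{div}X=P\Psi$. The choices $f=1,z_1,\dots,z_n$ show that $X$ is uniformly bounded in every $W^s$.

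If $\Re(sX\varrho)<0$ at a point of $M$ for some $s$ with $\Re s\geq0$, nearby orbits would leave $\Omega$ in finite time. Thus $X\varrho\geq0$ on $M$.

Given admissible pairs $(X_j,h_j)$, we may assume that $X_j\to X$ in $C^\infty(\overline\Omega)$ and $h_j\to h$ in $W^{1,1}_{\rm loc}$. Condition (1) passes to the limit. So does (2), by $h\leq\liminf h_j$, Montel's theorem and tautness.
\end{proof}

\subsection{Construction of the field}

\begin{prp}\label{blowup_prp}
If $p$ is an orbit accumulation point, there are an admissible pair $(X,h)$ and $c>0$ such that, for all small $\delta>0$,
\begin{equation}\label{pole}
h\geq c/\delta\qquad\text{on }B(p+\delta\nu_p,c\delta).
\end{equation}
\end{prp}

\begin{proof}
Let $y_j=\psi_j(o)\to p$, and write $y_j=p_j+d_j\nu_{p_j}$ with $p_j\in M$ and $d_j\to0$. Put
\[
\varphi_j=\psi_j^{-1},\qquad \mu_j=m(\varrho\circ\varphi_j),\qquad h_j=\varrho\circ\varphi_j/\mu_j.
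\]
By (Q1), $\varrho\circ\varphi_j\to0$ locally uniformly. We may assume that $h_j\to h$ in $W^{1,1}_{\rm loc}$.

\smallskip
\emph{The lower bound.} By \eqref{cauchy}, $\varrho\circ\varphi_j\gtrsim1$ on $B(y_j,cd_j)$ for a small $c$. Lemma \ref{mass_lem} gives
\begin{equation}\label{prepole}
\varrho\circ\varphi_j\gtrsim d_j/\delta\quad\text{on }B(p_j+\delta\nu_{p_j},c_1\delta),\qquad 2d_j\leq\delta\leq\delta_1.
\end{equation}
Taking $\delta=\delta_1$ and using \eqref{harnack}, we get $\mu_j\gtrsim d_j\gtrsim m(\varrho\circ\psi_j)$. The same argument with $\varphi_j$ and $\psi_j$ exchanged gives $m(\varrho\circ\psi_j)\gtrsim\mu_j$. Hence $d_j\approx\mu_j$, and \eqref{pole} follows from \eqref{prepole}.

\smallskip
\emph{The field.} Let $N$ be a smooth $(1,0)$-field on $\overline\Omega$ with $N\varrho=1/2$ near $M$, and put
\[
X_j(y)=\mu_j\,(d\psi_j)_{\varphi_j(y)}N(\varphi_j(y)).
\]
On each compact set, and for large $j$, we have $X_jh_j=1/2$ and $|X_j|\lesssim1/h_j\lesssim1$. For a unit vector $\xi$, let $\xi_j=d\varphi_j(\xi)$, which is locally bounded. Then
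\[
\dbar X_j(\overline\xi)=\mu_j\,d\psi_j(Y_j),\qquad Y_j=\dbar N(\overline{\xi_j}).
\]
Differentiating $N\varrho=1/2$ gives $\partial\varrho(Y_j)=L(N,\xi_j)$. By \eqref{cauchy} and the Cauchy--Schwarz inequality for $L$,
\begin{equation}\label{almost_hol}
|\dbar X_j(\overline\xi)|\lesssim\mu_j^{1/2}+L(\xi_j,\xi_j)^{1/2}
\end{equation}
on compact sets. The function $L(\xi_j,\xi_j)$ is locally bounded. It is also at most $-\mu_j\Delta h_j$, so it tends to zero in $L^1_{\rm loc}$. Thus $\dbar X_j\to0$ in $L^q_{\rm loc}$ for all $q<\infty$. By interior elliptic estimates, a subsequence of $X_j$ converges locally uniformly to a holomorphic field $X$, and $Xh=1/2$.

\smallskip
\emph{The orbits.} Fix $y$ and $s$ with $\Re s>-h(y)$. Let $\gamma_j$ solve $\gamma_j'=s\mu_jN(\gamma_j)$, $\gamma_j(0)=\varphi_j(y)$. For $0\leq t\leq1$ and large $j$,
\[
\varrho(\gamma_j(t))=\mu_j\big(h_j(y)+t\Re s\big)\gtrsim\mu_j.
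\]
The curve has length $O(\mu_j)$. It can therefore be covered by a chain of boundedly many balls of radius $\approx\mu_j$ whose doubles lie in $\Omega$. By \eqref{cauchy}, the positive superharmonic function $\varrho\circ\psi_j$ is $\gtrsim1$ on a ball of radius $\approx\mu_j$ about $\gamma_j(0)$. The weak Harnack inequality shows that it is $\gtrsim1$ along all of $\gamma_j$.

So the curves $\psi_j\circ\gamma_j$, which solve $y'=sX_j(y)$, stay in a compact subset of $\Omega$. They converge to a solution of $y'=sX(y)$ on $[0,1]$. Its endpoint depends holomorphically on $s$ and is the required $\Theta_s(y)$.
\end{proof}

\begin{rmk}
On null vectors of the Levi form, $L(\cdot,N)$ is a constant multiple of the D'Angelo form of $r$ \cite[Section 4.1]{DM}. Estimate \eqref{almost_hol} is a quantitative expression of its vanishing.
\end{rmk}

\section{Parabolic points}\label{parabolic_sec}

\begin{dfn}
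A point $p\in M$ is \textbf{parabolic} if $X(p)=0$ and $DX(p)=0$ for some admissible pair $(X,h)$. The set of parabolic points is denoted by $\Par$.
\end{dfn}

By Proposition \ref{pair_prp}, the set $\Par$ is compact.

\subsection{Vanishing of the linear part}

\begin{prp}\label{parabolic_prp}
Every orbit accumulation point is parabolic.
\end{prp}

We need two lemmas about an admissible pair $(X,h)$ along discs in $M$.

\begin{lem}\label{rank_lem}
Assume \eqref{pole}, and let $\Gamma$ be a disc in $M$, possibly constant, with $\Gamma(0)=p$. If $q=\Gamma(\zeta)$ with $\zeta$ small, then $X(q)=0$ and $DX(q)$ vanishes on $H_q$.
\end{lem}

\begin{proof}
Fix small $R,c'>0$. For $|w|\leq c'\delta$, the disc $\Gamma+\delta\nu_p+w$ maps $\D_R$ into a region where $\varrho\approx\delta$. It maps a disc of radius $\approx\delta$ about $0$ into the ball of \eqref{pole}. By \eqref{two_circles},
\[
h\gtrsim(\delta\log(1/\delta))^{-1}\quad\text{on }B(q+\delta\nu_p,c'\delta),\qquad q\in\Gamma(\D_{R/2}).
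\]
If $e\in H_q$ is a unit vector, then $q+\delta\nu_p+\lambda e\in\Omega$ for $|\lambda|\leq c''\delta^{1/2}$. A second use of \eqref{two_circles}, followed by \eqref{iterates}, gives
\[
|X(q+\delta\nu_p+\delta^{2/3}e)|\lesssim\delta\log^2(1/\delta).
\]
The vector on the left is $X(q)+\delta^{2/3}DX(q)e+O(\delta)$. Let $\delta\to0$.
\end{proof}

\begin{lem}\label{entire_lem}
Let $\Gamma$ be a disc in $M$ such that
\begin{equation}\label{drift}
X\circ\Gamma=0,\qquad DX(\Gamma)\,\xi=v_\Gamma(\xi)\,\Gamma'\quad(\xi\in\C^n).
\end{equation}
Then $\Gamma$ is constant.
\end{lem}

\begin{proof}
Suppose not, and let $\D_R$ be the largest disc to which $\Gamma$ extends holomorphically with values in $M$. By Liouville's theorem, $R<\infty$. All the terms in \eqref{drift} are holomorphic, so \eqref{drift} holds on $\D_R$. We use the semigroup to continue $\Gamma$ further.

Let $\Gamma'(\tau_0)\neq0$. Near $\Gamma(\tau_0)$ choose a holomorphic function $\tau$ with $\tau\circ\Gamma=\mathrm{id}$, and put
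\[
w(z)=v_{\Gamma(\tau(z))}\big(z-\Gamma(\tau(z))\big).
\]
Complete these to holomorphic coordinates $(\tau,w,u)$ in which the disc is $\{w=0,\,u=0\}$, and let $d=|w|+|u|$. Then $\varrho-\Re w$ vanishes to second order along the disc. By \eqref{drift},
\[
X\tau=w+O(d^2),\qquad Xu=O(d^2),\qquad Xw=Q_\tau(w,u)+O(d^3),
\]
where $Q_\tau$ is a holomorphic quadratic form depending holomorphically on $\tau$. Hence $2X\varrho=Q_\tau+O(d^3)$. Since $X\varrho\geq0$ on $M$, the number $Q_\tau(it,u)$ is real and nonnegative for all $t\in\R$, $u$ and $\tau$. Being holomorphic in $(\tau,u)$, it does not depend on them. Thus
\[
Q_\tau=-aw^2,\qquad a\geq0.
\]
The constant $a$ is determined by the two-jet of $X\varrho$, so it is the same on the whole connected set $\{\Gamma'\neq0\}$.

Put $\ell(x)=a^{-1}\log(1+ax)$, or $\ell(x)=x$ if $a=0$. For $|\vartheta|<\pi/2$, let $y_\delta\in\Omega$ have coordinates $(\tau_0,\delta e^{i\vartheta},0)$. Take $s=\sigma/\delta$, with $\sigma$ small and $\Re\sigma>0$. The equations above show that $d\lesssim\delta$ along the orbit of $y_\delta$ up to time $s$, and that at time $s$
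\[
w=\frac{\delta e^{i\vartheta}}{1+a\sigma e^{i\vartheta}}+O(\delta^2),\qquad
\tau=\tau_0+\ell(\sigma e^{i\vartheta})+O(\delta).
\]
Let $G_1(\sigma)$ be a subsequential limit of $\Theta_{\sigma/\delta}(y_\delta)$ as $\delta\to0$. It is holomorphic on the \emph{whole} half-plane $\Re\sigma>0$, and
\begin{equation}\label{continuation}
G_1(\sigma)=\Gamma\big(\tau_0+\ell(\sigma e^{i\vartheta})\big)\qquad\text{for small }\sigma.
\end{equation}
By tautness, $G_1$ takes its values in $M$.

Now let $|\tau_1|=R$. Choose $\alpha\in(-\pi,\pi)$ such that $e^{i\alpha}$ points strictly out of $\D_R$ at $\tau_1$, and put $\vartheta=\alpha/2$. For small $\eps>0$, depending only on $a$ and $\alpha$, we have
\[
\Re\big(e^{-i\vartheta}\ell^{-1}(xe^{i\alpha})\big)>0\qquad(0<x\leq\eps).
\]
Decreasing $\eps$, we arrange that $\tau_0=\tau_1-\eps e^{i\alpha}$ lies in $\D_R$ and that $\Gamma'(\tau_0)\neq0$. By \eqref{continuation}, the map $G_1(e^{-i\vartheta}\ell^{-1}(\tau-\tau_0))$ continues $\Gamma$ along $(\tau_0,\tau_1]$ to a neighborhood of $\tau_1$, with values in $M$. Since $\tau_1$ is arbitrary, this contradicts the maximality of $R$.
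\end{proof}

\begin{proof}[Proof of Proposition \ref{parabolic_prp}]
Take $(X,h)$ from Proposition \ref{blowup_prp}, and put $A(q)=DX(q)\nu_q$ for $q\in M$. By Lemma \ref{rank_lem} for the constant disc, it is enough to prove that $A(p)=0$. Assume the contrary.

Let $\widehat X$ be the Taylor series of $X$ at $p$, a formal holomorphic field. By \eqref{iterates} and \eqref{pole}, the series $(\widehat X^kz)(p+x\nu_p)$ is divisible by $x^k$. Therefore
\[
F(\sigma,x)=\sum_{k\geq0}\frac{\sigma^k}{k!}\,x^{-k}(\widehat X^kz)(p+x\nu_p)=G(\sigma)+xF_1(\sigma)+\cdots
\]
is a formal power series in $(\sigma,x)$. Since $F(sx,x)$ is the formal flow of $\widehat X$ at time $s$, we have $x\,\partial_\sigma F=\widehat X(F)$. The coefficient of $x$ in this identity is
\begin{equation}\label{formal}
G'=D\widehat X(G)\,F_1.
\end{equation}

By \eqref{pole}, the maps $\sigma\mapsto\Theta_{\sigma/\delta}(p+\delta\nu_p)$ are defined and bounded on $\D_c$. Their Taylor coefficients converge to those of $G$ as $\delta\to0$. Hence $G$ is convergent and, by tautness, is a disc in $M$. It satisfies $G(0)=p$ and $G'(0)=A(p)$.

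By Lemma \ref{rank_lem}, near $0$ we have $X\circ G=0$ and $DX(G)\xi=v_G(\xi)A(G)$. In particular $A\circ G$ is holomorphic. By \eqref{formal}, $G'=\mu\cdot(A\circ G)$ for a formal series $\mu$ with $\mu(0)=1$, and $\mu$ converges because $A(p)\neq0$. After a change of parameter, $G$ becomes a nonconstant disc satisfying \eqref{drift}. This contradicts Lemma \ref{entire_lem}.
\end{proof}

\subsection{The quadratic part}

For the rest of this section and in Section \ref{transport_sec}, fix $p\in\Par$ and an admissible pair with $X(p+y)=Q(y)+O(|y|^3)$, where $Q$ is a holomorphic quadratic map. Write $v=v_p$ and $\nu=\nu_p$.

\begin{prp}\label{quadratic_prp}\
\begin{itemize}
\item[a)] There is $a>0$ such that $v(Q(y))=-a\,v(y)^2$.
\item[b)] The group $\theta_t$ leaves every compact subset of $\Aut(\Omega)$ as $|t|\to\infty$.
\end{itemize}
\end{prp}

\begin{proof}
a) We have $2X\varrho(p+y)=v(Q(y))+O(|y|^3)$. So $v\circ Q$ is real and nonnegative on $\{\Re v=0\}$, and the formula holds with some $a\geq0$. On $U=\{\Re v>0\}$ define
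\[
h_*(y)=\liminf_{\delta\to0,\ y'\to y}\delta\,h(p+\delta y')\in[0,+\infty].
\]
We claim that $h_*(y)$ depends only on $v(y)$. Let $e\in H_p$ and $h_*(y)>T>0$. For $y'$ near $y$ and small $\delta$, the function $\lambda\mapsto\delta h(p+\delta(y'+\lambda e))$ is positive and superharmonic (or identically $+\infty$) for $|\lambda|<c\delta^{-1/2}$. It is at least $T$ on a fixed disc about $0$. By \eqref{two_circles} it is at least $T(1-o(1))$ at $\lambda=1$. Thus $h_*(y+e)\geq h_*(y)$, and the claim follows.

For small $\sigma>0$, the maps $y\mapsto\delta^{-1}(\Theta_{\sigma/\delta}(p+\delta y)-p)$ converge near any given point of $U$ to the local biholomorphism $\exp(\sigma Q)$. By \eqref{shift},
\[
h_*(\exp(\sigma Q)y)=h_*(y)+\sigma.
\]
If $a=0$, then $\exp(\sigma Q)$ preserves $v$, and so $h_*\equiv+\infty$. For every $T$ we then have $h\geq T/\delta$ on $B(p+\delta\nu,c\delta)$ when $\delta$ is small, with $c$ independent of $T$. Lemma \ref{mass_lem} gives $h\gtrsim T$ on a fixed ball, which is absurd.

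b) Otherwise the group is relatively compact, by (Q1). Applying \eqref{harnack} to $\varrho\circ\theta_{\pm t}$ gives $\varrho\circ\theta_t\approx\varrho$, uniformly in $t$. By Cauchy's inequalities, $J\theta_t\cdot(\Phi\circ\theta_t)$ is then bounded in any given $W^s$, provided $\Phi$ vanishes to high enough order on $M$. By \eqref{bell}, $J\theta_t$ and $J\theta_t\cdot\theta_t$ are bounded in $C^2(\overline\Omega)$. But
\[
\theta_t(p+y)=p+y+itQ(y)+O_t(|y|^3),
\]
so $J\theta_t(p)=1$ while the second derivatives of $\theta_t$ at $p$ are unbounded. This is a contradiction.
\end{proof}

We define the matrix $\cA=-a^{-1}DQ(\nu)$. Then
\begin{equation}\label{matrix}
DX(p+x\nu)=-ax\,\cA+O(|x|^2),\qquad v\circ\cA=2v.
\end{equation}
For example, on $\{\Re z_1>|z_2|^{2m}\}$ the field $-z_1^2\partial_{z_1}-m^{-1}z_1z_2\partial_{z_2}$ gives the eigenvalues $2$ and $1/m$.

\section{Transport of analytic discs}\label{transport_sec}

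In this section $\delta>0$ is small, and
\[
\kappa=1/100,\qquad t=\delta^\kappa,\qquad\eps=t^2.
\]
Constants may depend on $p$, on $X$ and on an integer $k\geq1$, but not on $\delta$ or on the discs. The discs are not assumed to have small diameter.

\subsection{Moving the center of a disc}

\begin{lem}\label{recenter_lem}
Let $g:\D\to\Omega$ be a disc with $g(\zeta)=y+O(\zeta^k)$ and $\varrho(y)\lesssim\delta$, and let $w\in\C^n$. There is a holomorphic map $W:\D_{1-\eps}\to\C^n$ such that
\[
W(\zeta)=w+O(\zeta^k),\qquad|W|\lesssim|w|/\eps,\qquad
|\partial\varrho_{g}(W)-\partial\varrho_y(w)|\lesssim\delta^{1/3}|w|.
\]
\end{lem}

\begin{proof}
Let $\omega_0=\partial\varrho\circ g$, a covector-valued function. We have
\[
|\partial_{\bar\zeta}\omega_0|^2\lesssim L(g',g')=-(\varrho\circ g)_{\zeta\bar\zeta}.
\]
By Jensen's formula, the integral of the right-hand side over $\D_{1-\eps/2}$ is $O(\delta/\eps)$. On the same disc $|\partial_{\bar\zeta}\omega_0|\lesssim1/\eps$. Splitting the integral at distance $\delta$ from the pole, we bound the Cauchy transform of $\partial_{\bar\zeta}\omega_0$ on this disc by
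\[
C\delta/\eps+C\big(\delta\eps^{-1}\log(1/\delta)\big)^{1/2}\lesssim\delta^{0.45}.
\]
So there is a holomorphic $\omega$ on $\D_{1-\eps/2}$ with $|\omega-\omega_0|\lesssim\delta^{0.45}$. The derivatives of $\omega-\omega_0$ of each order are bounded on $\D_{1/2}$. By interpolation they are $O(\delta^{0.4})$ at $0$. Since $\omega_0=\partial\varrho_y+O(|\zeta|^k)$, we may subtract a small polynomial from $\omega$ and obtain
\[
\omega=\partial\varrho_y+O(\zeta^k),\qquad|\omega-\omega_0|\lesssim\delta^{0.4}.
\]

The function $\varrho\circ g$ has integral $O(\delta)$ over $\D$ and Lipschitz constant $O(1/\eps)$ on $\D_{1-\eps/4}$. It is therefore $O((\delta/\eps^2)^{1/3})$ on $\D_{1-\eps/2}$. There $g$ stays close to $M$, and so $|\omega|\approx1$.

We now solve $\omega(\mathbf n)=1$ by the usual Koszul correction. Let $u=\overline\omega/|\omega|^2$. On $\D_{1-\eps}$, let $b_{jl}$ be the Cauchy transform of $u_j\partial_{\bar\zeta}u_l-u_l\partial_{\bar\zeta}u_j$, and put $\mathbf n_l=u_l-\sum_j\omega_jb_{jl}$. Then $\mathbf n$ is holomorphic, $\omega(\mathbf n)=1$ and $|\mathbf n|\lesssim1/\eps$. The map
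\[
W=w+\big(\partial\varrho_y(w)-\omega(w)\big)\mathbf n
\]
satisfies $\omega(W)=\partial\varrho_y(w)$. It has the required properties, because $\delta^{0.4}/\eps\leq\delta^{1/3}$.
\end{proof}

Suppose that $g(\zeta)=y+\xi\zeta^k+\cdots$, and that
\[
|y-p|\lesssim\delta,\qquad|w|\lesssim\delta,\qquad\Re v(w)\geq\delta^{5/4}.
\]
By \eqref{taylor} and the lemma,
\[
\varrho(g+W)=\varrho(g)+\Re v(w)+O(\delta^{4/3})>0.
\]
Hence $\zeta\mapsto(g+W)((1-\eps)\zeta)$ maps $\D$ into $\Omega$. Its expansion is
\begin{equation}\label{recentered}
y+w+\big(\xi+O(t^2|\xi|+\delta^{0.9})\big)\zeta^k+\cdots.
\end{equation}
We say that this disc is obtained by \textbf{recentering} $g$ at $y+w$.

\subsection{Descent and ascent}

A disc $g:\D\to\Omega$ has \textbf{data} $(\delta,\xi)$ if $g(\zeta)=p+\delta\nu+\xi\zeta^k+O(\zeta^{k+1})$. Let $d_\Omega$ be the Kobayashi distance.

\begin{prp}\label{moves_prp}
Fix $k\geq1$ and $\lambda\geq1$. There are $C_0,\delta_*>0$ such that the following holds for every disc $g$ with data $(\delta,\xi)$, $\delta\leq\delta_*$.
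\begin{itemize}
\item[a)] \emph{(Descent.)} There is a disc $g^-$ with data
\[
\delta^-=\delta(1-t+C_0t^2),\qquad\xi^-=(I-t\cA)\xi+O(t^2|\xi|+\delta^{0.9}).
\]
Moreover, for $s=t/(a\delta)$ and $|\zeta|\leq1/2$,
\begin{equation}\label{shadow}
d_\Omega\big(\Theta_s(g(\zeta)),g^-(\zeta)\big)\lesssim t^{3/2}.
\end{equation}
\item[b)] \emph{(Ascent.)} There is a disc $g^+$ with data
\[
\delta^+=\delta(1+2\lambda t+C_0t^2),\qquad\xi^+=\big(I+t(\lambda-i)\cA\big)\xi+O(t^2|\xi|+\delta^{0.9}).
\]
\end{itemize}
\end{prp}

\begin{proof}
Let $y=p+x\nu\in\Omega$ with $|x|\lesssim\delta$, and let $\Re s\geq0$, $|s|=t/(a\delta)$. Within distance $O(\delta)$ of $p$ we have $X=O(\delta^2)$ and $DX=O(\delta)$. So the orbit of $y$ up to time $s$ stays within $O(\delta t)$ of $y$. Proposition \ref{quadratic_prp} and \eqref{matrix} give
\begin{equation}\label{step}
v(\Theta_s(y)-p)=x(1-axs)+O(\delta t^2),\qquad (d\Theta_s)_y=I-axs\,\cA+O(t^2).
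\end{equation}

a) Take $x=\delta$ and $s=t/(a\delta)$, and put $g_1=\Theta_s\circ g$ and $w=p+\delta^-\nu-g_1(0)$. If $C_0$ is large, then
\[
|w|\lesssim\delta t,\qquad|v(w)|\lesssim\delta t^2,\qquad\Re v(w)\geq\delta t^2\geq\delta^{5/4}.
\]
Let $g^-$ be obtained by recentering $g_1$ at $p+\delta^-\nu$. Its data are given by \eqref{step} and \eqref{recentered}.

To prove \eqref{shadow}, note that $\varrho\circ g_1\gtrsim\delta$ on a disc of radius $\approx\delta$ about $0$. By \eqref{two_circles}, $\varrho\circ g_1\gtrsim\delta/\log(1/\delta)$ for $|\zeta|\leq1/2$. Lemma \ref{recenter_lem} gives $|\partial\varrho_{g_1}(W)|\lesssim\delta t^2$ and $|W|\lesssim\delta/t$. By \eqref{taylor},
\[
g_1(\zeta)+\sigma W(\zeta)\in\Omega\qquad(|\zeta|\leq1/2,\ |\sigma|\leq t^{-3/2}).
\]
So $d_\Omega(g_1,g_1+W)\lesssim t^{3/2}$ for $|\zeta|\leq1/2$. Replacing $\zeta$ by $(1-\eps)\zeta$ in $g_1$ adds only $O(t^2)$.

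b) First recenter $g$ at $p+x\nu$, with $x=\delta(1+i\lambda)+\delta^{5/4}$. Then apply $\Theta_s$ with $s=it/(a\delta)$. We have
\[
axs=-t(\lambda-i)+O(t^2),\qquad\Re\big(x(1-axs)\big)=\delta(1+2\lambda t)+O(\delta t^2).
\]
If $C_0$ is large, \eqref{step} allows us to recenter the resulting disc at $p+\delta^+\nu$. This gives $g^+$.
\end{proof}

\subsection{The spectral alternative}

\begin{prp}\label{finite_prp}
If all the eigenvalues of $\cA$ have positive real part, then $p$ is of finite type.
\end{prp}

\begin{proof}
Choose $\lambda$ so large that the eigenvalues of $(\lambda-i)\cA$ have positive real part. There are then a Hermitian norm $\|\cdot\|$ and $c>0$ such that
\[
\|(I+t(\lambda-i)\cA)\xi\|\geq(1+ct)\|\xi\|.
\]
Put $b=\min\{1/2,\,c/(6\lambda)\}$, which does not depend on $k$. Given $k$, decrease $\delta_*$ so that, whenever $\delta\leq\delta_*$ and $\|\xi\|\geq\delta^b$, an ascent gives
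\[
\|\xi^+\|\geq(1+ct/2)\|\xi\|,\qquad1+\lambda t\leq\delta^+/\delta\leq1+3\lambda t.
\]
Under these conditions an ascent does not decrease the ratio $\|\xi\|/\delta^b$.

Suppose that the type of $p$ exceeds some $T>1/b$. Then there is a germ $\gamma$ with $\operatorname{ord}(\gamma-p)=k$ and $\varrho\circ\gamma=O(|\zeta|^{Tk})$. For a small $c'>0$ and all small $\delta_0$, the disc
\[
\zeta\mapsto\gamma\big(c'\delta_0^{1/(Tk)}\zeta\big)+\delta_0\nu
\]
maps $\D$ into $\Omega$. It has data $(\delta_0,\xi_0)$ with $\|\xi_0\|\approx\delta_0^{1/T}$. Finitely many ascents lead to a disc with data $(\delta,\xi)$, where $\delta\geq\delta_*$ and
\[
\|\xi\|\gtrsim\delta_*^b\,\delta_0^{1/T-b}.
\]
As $\delta_0\to0$, this contradicts Cauchy's inequality, since $\Omega$ is bounded.
\end{proof}

\begin{prp}\label{chain_prp}
Suppose that $\cA$ has an eigenvalue with nonpositive real part. Then there are discs $g_j:\D\to\Omega$, increasing real times $S_j\to\infty$, numbers $e_j\to0$ and $c_0>0$ such that
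\[
g_j(0)\to p,\qquad|g_j'(0)|\geq c_0,
\]
\begin{equation}\label{chain}
\big|\Theta_{S_j-S_i}(g_i(\zeta))-g_j(\zeta)\big|\leq e_i\qquad(j\geq i,\ |\zeta|\leq1/2).
\end{equation}
\end{prp}

\begin{proof}
Let $\beta$ be an eigenvalue of least real part, say $\Re\beta=-b\leq0$. Let $\phi\neq0$ be a linear form with $\phi\circ\cA=\beta\phi$. By \eqref{matrix}, $\phi$ is not a multiple of $v$, so $\phi(e)\neq0$ for some $e\in H_p$. Take $k=1$ and a small $\delta_0$. Start from
\[
g_0(\zeta)=p+\delta_0\nu+\delta_0^{0.6}\zeta e,
\]
which lies in $\Omega$, and let $g_{j+1}=g_j^-$. Let $(\delta_j,\xi_j)$ be the data of $g_j$, and put
\[
t_j=\delta_j^\kappa,\qquad T_j=\sum_{l<j}t_l,\qquad S_j=\sum_{l<j}\frac{t_l}{a\delta_l}.
\]
Then $\delta_j\to0$ and $S_j\to\infty$. For fixed $\gamma>0$ we have $\delta_j^\gamma-\delta_{j+1}^\gamma\approx t_j\delta_j^\gamma$, and hence
\begin{equation}\label{sums}
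\sum_{j\geq i}t_j\delta_j^\gamma\lesssim\delta_i^\gamma.
\end{equation}
In particular $\sum t_j^2\lesssim t_0$, $\sum\delta_j^{0.9}\lesssim\delta_0^{0.89}$, and $t_j\approx t_0e^{-\kappa T_j}$.

The maps $\Theta_s$ do not increase $d_\Omega$, and $d_\Omega$ dominates a multiple of the Euclidean distance. So \eqref{shadow} and \eqref{sums} give \eqref{chain}, with $e_i=Ct_i^{1/2}$.

It remains to bound $\xi_j=g_j'(0)$ from below. In a suitable Hermitian norm,
\[
\|I-t\cA\|\leq1+(b+\kappa/2)t+O(t^2).
\]
The recursion for $\xi_j$ therefore gives $|\xi_j|\lesssim\delta_0^{0.6}e^{(b+\kappa/2)T_j}$. Let $\pi_j=\prod_{l<j}(1-t_l\beta)$, so that $|\pi_j|\approx e^{bT_j}$. Then
\[
\sum_j\left|\frac{\phi(\xi_{j+1})}{\pi_{j+1}}-\frac{\phi(\xi_j)}{\pi_j}\right|
\lesssim\sum_j\big(\delta_0^{0.6}\,t_j^2e^{\kappa T_j/2}+\delta_j^{0.9}\big)
\lesssim t_0\delta_0^{0.6}+\delta_0^{0.89}.
\]
For small $\delta_0$ this is less than $|\phi(\xi_0)|/2$. Hence $|\phi(\xi_j)|\gtrsim\delta_0^{0.6}$ for all $j$.
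\end{proof}

\section{Proof of the main theorem}\label{proof_sec}

\subsection{The type of parabolic points}

By Proposition \ref{parabolic_prp}, the following result contains the Greene--Krantz conjecture for our domains.

\begin{thm}\label{gk_thm}
Every parabolic point is of finite type.
\end{thm}

\begin{proof}
The set $\Par_\infty$ of parabolic points of infinite type is compact, by (Q3). Assume that it is not empty, and choose $p\in\Par_\infty$ with $R=|p|$ maximal. Fix an admissible pair whose field vanishes to second order at $p$. By Proposition \ref{finite_prp}, the hypothesis of Proposition \ref{chain_prp} holds. Let $\Gamma$ be a subsequential limit of the discs $g_j$. It is nonconstant, and $\Gamma(0)=p$. We show that $|\Gamma|\leq R$ on $\D_{1/2}$, which contradicts the maximum principle.

Fix a large $i$, and put $G_s=\Theta_s\circ g_i$ for $\Re s\geq0$. By \eqref{chain},
\[
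|G_s'(0)|\geq c_0/2\qquad\text{for }s=s_j:=S_j-S_i,\quad j>i.
\]
For small $\eta>0$, let $E_\eta$ be the set of purely imaginary $s$ with $|G_s'(0)|\geq\eta$. The function $\log|G_s'(0)|$ is subharmonic and bounded above on the right half-plane. So the complement of $E_\eta$ in the imaginary axis has harmonic measure at most $C/\log(1/\eta)$ at every $s_j$.

Consider any limit of the discs $G_s$ as $s\to\infty$ in $E_\eta$. It is nonconstant. By Proposition \ref{quadratic_prp} b) and (Q1), it lies in $M$ and consists of orbit accumulation points. These points are parabolic by Proposition \ref{parabolic_prp}. They are of infinite type because they lie on a nonconstant disc in $M$. They thus belong to $\Par_\infty$, and therefore
\[
\limsup_{s\to\infty,\ s\in E_\eta}|G_s(\zeta)|\leq R\qquad(\zeta\in\D).
\]
Now apply the Poisson inequality to the bounded subharmonic function $s\mapsto|G_s(\zeta)|$. Since $s_j\to+\infty$, we get
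\[
\limsup_{j\to\infty}|G_{s_j}(\zeta)|\leq R+C/\log(1/\eta).
\]
Let $\eta\to0$ and use \eqref{chain}. This gives $|\Gamma|\leq R+e_i$ on $\D_{1/2}$. Finally let $i\to\infty$.
\end{proof}

\subsection{From accumulation points to the whole boundary}

The last step uses the Bergman kernel away from the diagonal, in the spirit of Bell's work on sequences of automorphisms \cite{Bell87}.

\begin{proof}[Proof of Theorem \ref{main_thm}]
Let $\varphi_j$ leave every compact subset of $\Aut(\Omega)$. After passing to a subsequence, $\varphi_j$ and $\varphi_j^{-1}$ converge locally uniformly to holomorphic maps into $M$. Their values are orbit accumulation points, so they are of finite type by Proposition \ref{parabolic_prp} and Theorem \ref{gk_thm}. Both limits are therefore constant, say $p$ and $p'$. In particular $J\varphi_j$ and $J\varphi_j^{-1}$ tend to zero uniformly on $B$.

Let $\Sigma\subset M$ be the set of points of infinite type. It is compact by (Q3), invariant under $\Aut(\Omega)$ by (Q2), and it contains neither $p$ nor $p'$. For $y\in\Sigma$ and $w\in B$, the transformation rule for the Bergman kernel reads
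\[
J\varphi_j(y)\,K(\varphi_j(y),w)=K(y,\varphi_j^{-1}(w))\,\overline{J\varphi_j^{-1}(w)}.
\]
By (Q4), the right-hand side tends to zero uniformly.

For no $x\in\overline\Omega$ does $K(x,\cdot)$ vanish identically on $B$. If it did, it would vanish on $\Omega$, and $P\Phi(x)=0$ for all $\Phi\in C_c^\infty(\Omega)$. By (Q2) and density, the same would hold for all $\Phi$ vanishing to high order on $M$, including one with $P\Phi=1$. By compactness, $\sup_{w\in B}|K(x,w)|$ is bounded below for $x\in\overline\Omega$.

It follows that $J\varphi_j\to0$ uniformly on $\Sigma$. By symmetry, so does $J\varphi_j^{-1}$. But $J\varphi_j^{-1}(\varphi_j(y))\,J\varphi_j(y)=1$ for every $y\in\Sigma$. Hence $\Sigma$ is empty.
\end{proof}

\begin{rmk}
The plurisubharmonic defining function plays three roles. It gives the regularity of the Bergman projection. It makes a D'Angelo form vanish, which is used in \eqref{almost_hol}, along discs in $M$, and in Lemma \ref{recenter_lem}. Finally, it gives the exact order $1/\delta$ in \eqref{pole}, which makes the series $G$ converge in the proof of Proposition \ref{parabolic_prp}. Our argument does not yield \eqref{pole} when the Diederich--Forn\ae ss index equals one without being attained, and we leave that case, as well as the case of smaller index, open.
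\end{rmk}

\end{document}
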